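\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\Z{\mathbf Z}\def\Q{\mathbf Q}\def\C{\mathbf C}\def\R{\mathbf R}
\def\cO{\mathcal O}\def\cL{\mathcal L}\def\cA{\mathcal A}\def\cM{\mathcal M}\def\cS{\mathcal S}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Fitt}{Fitt}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}

\title{The equivariant main conjecture for totally imaginary fields at ordinary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small\paragraph{Abstract.}
Let $F$ be a finite extension of a CM field with a $p$-ordinary CM type. We show that, over any abelian extension of $F$, the $p$-adic $L$-function of Katz and Kings--Sprang generates the Fitting ideal of a Ritter--Weiss module. All CM types and all ordinary primes are allowed, including $p=2$ and ramified primes. In particular we obtain the main conjecture for CM fields with no exceptional primes. The class number formula determines certain leading terms up to replacing every character by a fixed power, and a congruence between Hilbert modular forms shows that this power is the first. We use the recently announced algebraic independence of $p$-adic logarithms.}

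\tableofcontents

\section{Introduction}

Let $K$ be a CM field and $F$ a finite extension of $K$, of degree $2r$ over $\Q$. Let $p$ be a prime, and fix an isomorphism $\C\cong\C_p$. Let $\Sigma$ be the set of embeddings of $F$ extending a given CM type of $K$. Write $P$ and $\overline P$ for the sets of $p$-adic primes induced by $\Sigma$ and by $\overline\Sigma$. We assume that $\Sigma$ is \emph{ordinary}, meaning that $P\cap\overline P=\emptyset$.

Hecke $L$-functions have critical values only over totally real fields and over fields such as $F$. In the totally real case, Dasgupta, Kakde, and Silliman \cite{dks} identify the Stickelberger element with the determinant of a presentation of a Ritter--Weiss module. We prove the corresponding statement for $F$.

Let $S$ be a nonempty finite set of primes of $F$, disjoint from $P$. Let $G_S$ be the Galois group of the maximal abelian extension of $F$ unramified outside $S\cup P$. Let $G=\Gal(L/F)$ be a quotient of $G_S$ that is the product of a finite group and $\Z_p^a$, where $a\ge0$. Let $X_S(L)$ be the Galois group of the maximal abelian pro-$p$ extension of $L$ that is unramified outside $P$ and split at $S$. In \S\ref{s:rw} we define a $\Z_p[[G]]$-module $\nabla_S(L)$, presented by a square matrix, with an exact sequence
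\begin{equation}\label{e:nabla}
0\to X_S(L)\to\nabla_S(L)\to\bigoplus_{v\in S}\Z_p[[G/G_v]]\to\Z_p\to0 .
\end{equation}
Let $\cO$ be the ring of integers of a large enough finite extension of the completion of $\Q_p^{\rm ur}$. Let $\Theta_S\in\cO[[G_S]]$ be the $p$-adic Hecke $L$-function of $(F,\Sigma)$ with the Euler factors at $S$ removed. It is characterized by Proposition~\ref{p:interp}.

\begin{theorem}\label{t:main}
We have
$\Fitt_{\Z_p[[G]]}(\nabla_S(L))\cdot\cO[[G]]=\Theta_S\cdot\cO[[G]]$.
\end{theorem}

There is no condition on $p$ beyond ordinarity, and none on $\#G$, on class numbers, or on $\mu$-invariants. The proof uses the following case of the $p$-adic Schanuel conjecture, where $\log_pp=0$.

\begin{theorem}[\cite{oai}]\label{t:ai}
If the $p$-adic logarithms of some nonzero algebraic numbers are linearly independent over $\Q$, then they are algebraically independent.
\end{theorem}

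Theorem~\ref{t:ai} was announced in December 2026. As far as we know it has not been refereed, and we have not checked its proof. A reader who does not wish to rely on it should regard our results as conditional on it. It is used only in Lemmas~\ref{l:leo} and~\ref{l:trans}.

\subsection{Consequences}

\begin{corollary}\label{c:imc}
Let $L$ be a finite extension of the compositum of all $\Z_p$-extensions of $F$, with $G=\Delta\times\Z_p^a$, and let $\chi$ be a faithful character of $\Delta$. Let $S$ consist of $\overline P$ and the primes not above $p$ that ramify in $L$. Let $X$ be the Galois group of the maximal abelian pro-$p$ extension of $L$ unramified outside $P$. Then $\chi(\Theta_S)$ generates the characteristic ideal of the $\chi$-part of $X$ in $\cO[[\Z_p^a]][1/p]$, and in $\cO[[\Z_p^a]]$ if $p\nmid\#\Delta$.
\end{corollary}

For $F=K$ this is the main conjecture for CM fields, formulated by Hida and Tilouine \cite{ht94}.

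\begin{corollary}\label{c:av}
Let $A$ be an abelian variety over a number field $F$, with complex multiplication by a CM field defined over $F$. Suppose that $A$ is potentially ordinary above $p$. Then the $p^\infty$-Selmer group of $A/F$ is finite if and only if $L(A/F,1)\ne0$.
\end{corollary}

\subsection{Prior work and potential generalization}

The measure $\Theta_S$ is due to Katz \cite{katz} and Hida--Tilouine \cite{ht93} for CM fields. It was constructed by Colmez--Schneps \cite{cs} for certain extensions of imaginary quadratic fields, and by Kings--Sprang \cite{ks} in general.

When $F$ is imaginary quadratic, the main conjecture was proved by Rubin \cite{rubin} using elliptic units; see \cite{jlk} for equivariant forms. For other $F$ no such Euler system is known. For CM fields, Hida and Tilouine \cite{ht93,ht94} proved a divisibility in the anticyclotomic variables, and Hida \cite{hida} proved equality there in many cases. Hsieh \cite{hsieh} proved one divisibility in all variables, under hypotheses on $p$ and $\chi$. Betina and Hsieh \cite{bh} proved a leading term formula at trivial zeros for anticyclotomic characters, assuming Leopoldt hypotheses and that $p$ is prime to $6$, to the discriminant of $K^+$, and to the relative class number. These methods use Shimura varieties attached to $F$, which are not available when $F$ is not a CM field.

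We do not treat non-ordinary primes or non-abelian $G$, and we prove nothing about Stark's conjecture.

\subsection{Leading terms}

We now sketch the proof. Let $\chi$ be a character of $F$ of finite order. Remove from $\Theta$ the Euler factors at some auxiliary primes where $\chi$ is trivial, and deform $\chi$ by characters ramified at those primes. Theorem~\ref{t:main} predicts that the leading term is $\Theta(\chi)$ times a regulator $\cL(\chi)$, which is a polynomial in the deformation variables. This is an analogue of Gross's refined class number formula \cite{gross}, and we prove it as Theorem~\ref{t:lead}. There are three steps.

\begin{itemize}
\item For $\chi=1$ the formula follows from the construction of $\Theta$. Applied over extensions of $F$, it gives the product of the formulas over the Galois conjugates of $\chi$.
\item For well chosen primes, the regulators of these conjugates are distinct irreducible polynomials. Unique factorization gives the formula for $\chi$, but with $\cL(\chi^k)$ in place of $\cL(\chi)$ for some $k$. Artin formalism shows that $k$ does not depend on $F$ or $\chi$.
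\item It therefore suffices to compute $k$ for one anticyclotomic character of a CM field. There the method of Hida and Tilouine is needed only at one point in characteristic zero, and so it works for every $p$.
\end{itemize}

In \S\ref{s:red} we deduce Theorem~\ref{t:main} from Theorem~\ref{t:lead}. The class in \S\ref{s:eis} is a simplified form of that of Kings--Sprang. The computation in \S\ref{s:triv} adapts the treatment of trivial zeros by Spiess \cite{spiess} and Dasgupta--Spiess \cite{ds}, and it refines an analogue of Colmez's residue formula \cite{colmez}. The auxiliary primes are those of Kolyvagin and Taylor--Wiles, handled with ultrafilters as in \cite{sweeting}.

\section{Definitions and functorial properties}

A \emph{field} will be a finite extension of $K$, with the lifted $\Sigma$ and $P$. Put $F_P=\prod_{v\in P}F_v$, with ring of integers $O_P$, and $\Nm(a)=\prod_{\sigma\in\Sigma}\sigma(a)\in\Q_p$. We view Galois characters as idele class characters, with uniformizers corresponding to the arithmetic Frobenius $\Fr_v$. A subscript $v$ denotes a local component. We write $S(\chi)$ for the set of primes outside $P$ where $\chi$ ramifies.

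\subsection{Units}

\begin{lemma}\label{l:leo}
The logarithm maps $O_F^\times\otimes\Q_p$ isomorphically onto the elements of trace zero in $F_P$.
\end{lemma}

\begin{proof}
The image has trace zero, since $\Nm$ sends units to roots of unity. Let $\varepsilon_1,\dots,\varepsilon_{r-1}$ be independent units, and suppose that an $(r-1)\times(r-1)$ minor of $(\log_p\sigma\varepsilon_i)$ vanishes. By Theorem~\ref{t:ai}, it vanishes as a polynomial in a $\Q$-basis of the span of its entries. It then still vanishes when $\log_p$ is replaced by $\log|\cdot|$. This contradicts Dirichlet's theorem.
\end{proof}

We record three consequences. First, $G_\emptyset$ has $\Z_p$-rank one. Fix a nonzero $\tau_0\colon G_\emptyset\to\Z_p$. On $O_P^\times$ it is a multiple of $\log_p\Nm$. We have $\tau_0(\Fr_v)\ne0$ for all $v\notin P$. Indeed, if $\pi$ generates a power of $v$, then $\Nm\pi$ is a $p$-adic unit of complex absolute value greater than $1$.

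Second, for each prime $w\notin P$ there is a unique
\[ u_w\in O_F[1/w]^\times\otimes\Q_p\quad\text{with}\quad\ord_wu_w=1,\quad\log u_w\in\Q_p\subset F_P . \]
Its denominator is bounded independently of $w$.

Third, there is a constant $c$, depending only on $F$, such that for any $w\notin P$ and any character $\phi\colon O_w^\times\to\Z/p^M$, the character $p^c\phi$ extends to $G_{\{w\}}$.

\subsection{Ritter--Weiss modules}\label{s:rw}

Put $\Lambda=\Z_p[[G]]$, and view $\Lambda$-modules $T$ as Galois modules. Let $j$ be the inclusion of $\operatorname{Spec}O_F-(S\cup P)$ in $\operatorname{Spec}O_F-P$. Define
\[ C_S(T)=R\Gamma(\operatorname{Spec}O_F-P,\ j_!T). \]
For finite $T$, this complex has no $H^0$ because $S\neq\emptyset$, and no $H^3$ because $P\ne\emptyset$. Its Euler characteristic is trivial by Tate's formulas, since $[F_P:\Q_p]=r$. Hence $C_S(\Lambda)$ is represented by a square matrix $\Phi_S$ in degrees $1$ and $2$, and $C_S(T)$ is obtained from it by base change. Put
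\[ \theta_S=\det\Phi_S,\qquad\nabla_S(L)=\operatorname{coker}({}^t\Phi_S). \]
Then $\Hom_\Lambda(\nabla_S(L),T)=H^1(C_S(T))$, which gives (\ref{e:nabla}), and $\theta_S$ generates the Fitting ideal.

If $T$ has rank one and is unramified at $v$, then adding $v$ to $S$ multiplies the determinant by $1-\Fr_v^{-1}$. By Shapiro's lemma, the determinant for a finite extension of $F$ in $L$ is the norm of $\theta_S$. Both statements hold up to units. For $\chi$ of finite order, Lemma~\ref{l:leo} applied to the field cut out by $\chi$ gives
\begin{equation}\label{e:nonzero}
\theta_S(\chi)\neq0\quad\text{if }\chi|_{G_v}\ne1\text{ for all }v\in S,\text{ or if }\chi=1\text{ and }\#S=1 .
\end{equation}

\subsection{The Eisenstein class}\label{s:eis}

Let $B_K/\overline\Q$ be the CM abelian variety of the given type with period lattice $O_K$. Put $B=B_K\otimes_{O_K}O_F$, so that $B(\C)=\C^\Sigma/O_F$. It has good ordinary reduction over $\cO$. Its formal group $\widehat B$ is a split formal torus with torsion subgroup $F_P/O_P$.

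Fix a faithful character $\mathbf e$ of $\Q_p/\Z_p$. Identify the character group $X$ of $\widehat B$ with the inverse different $x_0O_P$, so that the character $q^x$ takes the value $\mathbf e(\Tr xt)$ at the torsion point $t$. In the coordinates of $\C^\Sigma$ we have $q^x=\exp\sum_\sigma\varpi_\sigma\sigma(x)z_\sigma$. The period ratio $\varpi_\sigma$ depends only on $\sigma|_K$. Put $\varpi=\prod\varpi_\sigma$.

Let $\omega$ be the wedge product of the $dq^x/q^x$ over a basis of $X$. Then $\cA=\Omega^r(\widehat B)=\cO[[X]]\omega$ is the space of measures on $X$. Put $V=1+p^2O_P$. Restrict a measure to $x_0V$, write $x=x_0a^{-1}$, and multiply by $\Nm(a)$. This gives a $V$-equivariant map from $\cA$ to the space $\cM$ of measures on $V$, and it kills $\omega$.

Choose a finite set $S'\supset S\cup\overline P$, disjoint from $P$, that generates the ray class group modulo $p^2O_P$. Let $\Gamma$ be the group of $S'$-units lying in $V$. It is free of rank $r-1+\#S'$. Put $U=\Gamma\cap O_F^\times$.

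Now work over $R=\cO/p^M$. The schemes $B_{\mathfrak a}=B\otimes\mathfrak a$, for fractional ideals $\mathfrak a$ supported on $S'$, form a tower of \'etale covers with formal group $\widehat B$. The group $\Gamma$ acts on this tower. Since $O_F$ acts on $H^1(B,\cO_B)$ through $\overline P$, we have
\[ \varinjlim R\Gamma(B_{\mathfrak a},\Omega^r)=R\omega . \]
Let $\cS=C_c^\infty(F_{S'},R)$, and let $\cS^0$ consist of the functions vanishing at $0$. A function in $\cS$ that is invariant under $\mathfrak a$ is a combination of torsion sections of $B_{\mathfrak a}$. It has a cycle class in the local cohomology of $\Omega^r$, which lies in degree $r$. Restriction to $\widehat B$ retains only the section $0$. We obtain a map of triangles of $\Gamma$-modules
\[
\begin{array}{ccccc}
\cS^0[-r]&\to&\cS[-r]&\to&R[-r]\\
\downarrow&&\downarrow&&\downarrow\\
(\cA/R\omega)[-1]&\to&R\omega&\to&\cA .
\end{array}
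\]
Projecting the outer arrows to $\cM$ gives
\[ \mathrm{Eis}\in\operatorname{Ext}^{r-1}_\Gamma(\cS^0,\cM),\qquad\delta\in H^r(\Gamma,\cM). \]
The connecting map for $0\to\cS^0\to\cS\to R\to0$ sends $\mathrm{Eis}$ to $\pm\delta$.

\begin{lemma}\label{l:delta}
Up to a unit, the total mass of $\delta$ in $H^r(\Gamma,R)$ is the alternating form $\det(\log\gamma_1,\dots,\log\gamma_r)$, computed in a basis of $\log V$.
\end{lemma}

\begin{proof}
The statement concerns only the formal torus, so we may take $R=\Z/p^M$. Let $X$ act on $\cA$ by multiplication. The cycle class of the origin is fixed by $X\rtimes\Gamma$, so it gives a class in $H^r(X\rtimes\Gamma,\cA)$. Its restriction to $X$ is the Koszul generator of $H^r(X,\cA)=R$, and $H^i(X,\cA)=0$ for $i\ne r$. This holds for both abstract and continuous cohomology. So our class is the restriction of a generator of $H^r_{\rm cts}(X\rtimes V,\cA)$.

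It remains to see that its image generates $H^r_{\rm cts}(V,\cM)\cong R$, since the total mass of a generator is a fundamental class of $V$. We may check this modulo $p$, after restricting to $V_n=1+p^nO_P$ and to measures on $Y=x_0V_n$. Now $Y$ is a coset of $p^nX$, and the restricted class comes from the analogous generator for the group of affine maps of $Y\cong O_P$. The total mass of that generator is inflated from a finite quotient independent of $n$. For large $n$, the group $V_n$ maps to this quotient as the translations do, by way of $p^{-n}\log\colon V_n\cong O_P$. On the translations the total mass is a generator.
\end{proof}

\subsection{The $p$-adic $L$-function}

For $v\in S'$, let $c_v\in H^1(F_v^\times,C_c(F_v^\times/O_v^\times,\Z))$ be the cocycle $a\mapsto1_{O_v}-1_{aO_v}$. Put
\[ \vartheta=\Bigl(\bigcup_{v\in S'}c_v\Bigr)\cap[\Gamma]\in H_{r-1}\bigl(\Gamma,C_c(F_{S'}^\times/O_{S'}^\times,\Z)\bigr), \]
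where $O_{S'}^\times=\prod_{v\in S'}O_v^\times$. By Poincar\'e duality, $\vartheta=\pm\sum_i[U]\otimes1_{a_iO_{S'}^\times}$, where the $a_i$ represent the ray classes.

Let $f$ be a continuous $R$-valued function on $G_S$. Multiply $\vartheta$ by the pullback of $f$ to $F_{S'}^\times\times V$. Extend functions by zero at $v\in S$, and apply $1_{aO_v^\times}\mapsto1_{aO_v}$ at $v\in S'-S$. This gives a class in $H_{r-1}(\Gamma,\cS^0\otimes C(V,R))$, and we define $\Theta_S(f)$ to be its pairing with $\mathrm{Eis}$. Letting $M\to\infty$ gives $\Theta_S\in\cO[[G_S]]$.

A character $\kappa$ of $G_S$ has \emph{weight} $m$ if $\tilde\kappa(a)=\kappa(a)\Nm(a_P)^m$ is locally constant. Then $\tilde\kappa$ is an algebraic Hecke character. Let $\gamma(\cdot)$ be Tate's local factor for $F_P$, defined by $Z(\widehat h,\eta^{-1}|\cdot|)=\gamma(\eta)Z(h,\eta)$ using $\mathbf e\circ\Tr$ and the self-dual measure.

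\begin{prop}\label{p:interp}
For a suitable orientation of $\Gamma$, and for $\kappa$ of sufficiently large weight $m$,
\[ \Theta_S(\kappa)=c_F\,\kappa_P(x_0)\,\gamma(\tilde\kappa_P|\cdot|)\,(m-1)!^r\,\varpi^{-m}\,L_{S\cup P}(\tilde\kappa^{-1},0), \]
where $c_F$ is a $p$-adic unit depending only on $F$.
\end{prop}

\begin{proof}
Let $D=\prod_\sigma\partial/\partial z_\sigma$. It commutes with $U$, and acts on measures as multiplication by $\varpi\Nm(x)$. A multiple of $D$ acts as $\Nm(x/x_0)$ and is defined over $\cO$. Invariant derivations kill $H^*(B_{\mathfrak a},\Omega^r)$, so this multiple is nilpotent on the $U$-equivariant cohomology of $B_{\mathfrak a}$. Let $\phi$ be a cycle with support $Z\not\ni0$. It follows that $D^{m-1}\mathrm{Eis}(\phi)$ can be computed, for large $m$, by differentiating any equivariant class in $H^{r-1}(B_{\mathfrak a}-Z,\Omega^r)$ whose residue is a fixed high derivative of $\phi$. We can do this over $\C$, where we may also shrink $U$.

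For $h\in\R_{>0}^r/\R_{>0}$, put $s_i=h_i\bar z_i$. Consider the Cauchy--Fantappi\`e form
\[ \beta(z)=(r-1)!\,\Bigl(\sum s_iz_i\Bigr)^{-r}\sum_i(-1)^{i-1}s_i\bigwedge_{l\ne i}ds_l\wedge dz . \]
It is $U$-invariant and $(\bar\partial+d_h)$-closed. For fixed $h$ it represents $\pm dz/\prod z_i$. The series $\sum_\lambda\phi(\lambda)D^{m-1}\beta(z-\lambda)$ converges absolutely for $m\ge3$, and so represents the class we want. The integral of $\beta$ over all $h$ is $\pm dz/\prod z_i$. After unfolding, the cap product with $[U]$, evaluated at a torsion point $t$, is
\[ \pm(m-1)!^r\sum_{\lambda\bmod U}\phi(\lambda)\Nm(\lambda-t)^{-m}\,dz . \]

The test function at $P$ is $\Nm(x/x_0)^{m-1}g(x)$, where $g(x_0y)=\tilde\kappa_P^{-1}(y)1_V(y)$. Expand $g$ in the characters $\mathbf e(\Tr xt)$. Let $d=|x_0|$ be the discriminant of $O_P$, so that $X$ has self-dual volume $d^{1/2}$. Write $\omega=\varpi\Delta\,dz$; then $d\Delta^2$ is a unit. Summing over the $a_i$ gives
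\[ \Theta_S(\kappa)=\pm\Nm(x_0)^{1-m}\Delta^{-1}d^{-1/2}(m-1)!^r\varpi^{-m}\int f(b)\tilde\kappa^{-1}(b)\,d^\times b . \]
The integral is over the finite ideles, with $V$ and each $O_v^\times$ for $v\notin P$ of volume $1$. Here $f_P=\widehat g$, $f_v=\kappa_v1_{O_v^\times}$ for $v\in S$, and $f_v=1_{O_v}$ otherwise. The local integral at $P$ equals $\gamma(\tilde\kappa_P|\cdot|)\tilde\kappa_P(x_0)d$. This proves the formula, with $c_F=\pm\Nm(x_0)\Delta^{-1}d^{1/2}$.
\end{proof}

\subsection{Functorial properties}

The values in Proposition~\ref{p:interp} determine $\Theta_S$. In particular it does not depend on $S'$, and on $G_S$ we have
\begin{equation}\label{e:euler}
\Theta_{S\cup\{v\}}=(1-\Fr_v^{-1})\Theta_S .
\end{equation}
For $\chi\ne1$ of finite order put $\Theta(\chi)=\Theta_{S(\chi)}(\chi)$. If $S(\chi)$ is empty, this is defined by (\ref{e:euler}).

Next, $L$-functions are inductive, and $\gamma$-factors are inductive up to constant roots of unity. This gives the following \emph{Artin formalism}. Suppose $\sum n_i\Ind_{F_i}^F\chi_i=0$, with the $\chi_i$ of finite order. Then, as a function of the character $\kappa$ of $G_S$,
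\begin{equation}\label{e:artin}
\prod_i\Theta_{F_i,S\cup S(\chi_i)}(\chi_i\kappa)^{n_i}=c\,\kappa(g)
\end{equation}
for a $p$-adic unit $c$ and some $g\in G_S$.

Finally, let $S\supset\overline P$. Comparing Proposition~\ref{p:interp} with the interpolation theorem of \cite{ks} (or \cite{katz,ht93} for $F=K$) shows that $\Theta_S$ is the measure constructed there, up to a constant, a group element, and the sign convention for reciprocity. We need that theorem in the following form. Let $\kappa$ be the $p$-adic avatar of a Hecke character $\tilde\kappa\colon(\alpha)\mapsto\prod_{\sigma\in\Sigma}\sigma(\alpha)^{a_\sigma}\bar\sigma(\alpha)^{-b_\sigma}$, with $a_\sigma\geq1$ and $b_\sigma\ge0$. If $\tilde\kappa$ is unramified at $p$, then
\begin{equation}\label{e:katz}
\Theta_S(\kappa)=c\,A(\kappa)\prod_\sigma(a_\sigma-1)!\prod_{v\in P}\Bigl(1-\frac{\tilde\kappa(v)}{\mathbf Nv}\Bigr)\cdot L_S(\tilde\kappa^{-1},0),
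\end{equation}
where $c\neq0$ and the period factor $A$ is multiplicative in $\kappa$. At ramified $v\in P$, a Gauss sum replaces the displayed factor.

\section{Leading terms}

\subsection{Ultraprimes and regulators}

Fix a nonprincipal ultrafilter on the positive integers $M$. All statements about sequences are meant along it. A sequence of elements of $\Z/p^M$ has a limit in $\Z_p$. A sequence of elements of $\cO/p^M$ has a limit in the completed ultrapower $\cO^\sharp$, a discrete valuation ring that is faithfully flat over $\cO$.

An \emph{ultraprime} is a sequence $v=(v_M)$ of primes of $F$ with $\mathbf Nv_M\equiv1\pmod{p^M}$. We write $\log_v\colon O_{v_M}^\times\to\Z/p^M$ for the power residue symbol. An \emph{ultracharacter} is a sequence of homomorphisms $\Gal(\overline F/F)\to\Z/p^M$. A \emph{datum} $(S,\tau)$ consists of a finite set $S$ of ultraprimes and primes of $\overline P$, together with ultracharacters $\tau_1,\dots,\tau_t$ unramified outside $S\cup P$. We write
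\[ \tau=\sum T_i\tau_i,\qquad\kappa=\prod(1+T_i)^{\tau_i} . \]

Let $\chi$ be of finite order and unramified at $S\neq\emptyset$. Put
\[ \Theta[\chi]=\lim_M\Theta_{S\cup S(\chi)}(\chi\kappa)\in\cO^\sharp[[T_1,\dots,T_t]] . \]
Let $N$ be the field cut out by $\chi$, and let $S_\chi\subset S$ consist of the primes that split in $N$. For $w\in S_\chi$, choose $\tilde w\mid w$ in $N$. This gives an embedding $N\subset F_w$. Define
\[ u_{w,\chi}=\sum_{h\in\Gal(N/F)}\chi(h)^{-1}h(u_{\tilde w}),\qquad\cL(\chi)=\det\bigl(\tau_v(u_{w,\chi})\bigr)_{v,w\in S_\chi}. \]
The entries are linear forms in the $T_i$. They make sense because the denominators are bounded.

For any finite Galois extension $N/F$ unramified at $S$, the matrix $(\tau_v(u_w))$, indexed by the primes of $N$ above $S$, commutes with $\Gal(N/F)$. Up to nonzero constants, the regulators of characters of intermediate fields are its determinants on the corresponding eigenspaces. Thus the regulators also satisfy Artin formalism.

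The complexes $C_S$ also have limits. They are given by square matrices of bounded size, which converge entrywise over a compact coefficient ring. Exact triangles and Poitou--Tate duality pass to the limit.

\begin{lemma}\label{l:bock}
Let $\chi\ne1$ be of finite order with $\theta_S(\chi)\ne0$. Let $Q$ be a finite set of primes or ultraprimes outside $S\cup P$ at which $\chi$ is trivial, and let $\tau$ be unramified outside $S\cup Q\cup P$. Then the determinant of $C_{S\cup Q}(\chi\kappa)$ is $\pm\theta_S(\chi)\det(\tau_v(u_{w,\chi}))_{v,w\in Q}$ plus terms of degree greater than $\#Q$.
\end{lemma}

Here the matrix of $C_{S\cup Q}(\chi\kappa)$ is chosen to reduce at $T=0$ to
$\bigl(\begin{smallmatrix}\Phi_S&0\\ *&0\end{smallmatrix}\bigr)$. This is possible by the triangle
\begin{equation}\label{e:tri}
C_{S\cup Q}\to C_S\to\bigoplus_{v\in Q}R\Gamma(O_F/v,\,\cdot\,).
\end{equation}

\begin{proof}
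By (\ref{e:tri}), the kernel and cokernel at $T=0$ both have bases indexed by $Q$. The term of degree $\#Q$ is $\theta_S(\chi)$ times the determinant of the Bockstein map between them. This map is cup product with $\tau$. It sends the class of $1\in H^0(F_v,\chi)$ to the class of $\pm\tau_v\in H^1(F_v,\chi)$. Under Poitou--Tate duality, the Kummer classes of the $u_{w,\chi}$ form the basis dual to that of the cokernel. They pair with $\tau_v$ to give $\tau_v(u_{w,\chi})$.
\end{proof}

\subsection{The trivial character}\label{s:triv}

\begin{prop}\label{p:res}
\begin{enumerate}
\item For $w\notin P$, the value $\Theta_{\{w\}}(1)$ is a unit times $\#X_{\{w\}}(F)$.
\item For a datum with $\#S=s\geq1$, the series $\Theta[1]$ has no terms of degree less than $s-1$. Its term of degree $s-1$, multiplied by the linear form $\tau_P(\exp p^2)$, is a nonzero constant times $\cL(1)$.
\end{enumerate}
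\end{prop}

\begin{proof}
Work at a finite stage, modulo $(T_1,\dots,T_t)^s$, and fix $v_0\in S$. The class $\kappa\vartheta$ is the cap product of $[\Gamma]$ with $\kappa_P$ and the classes $\kappa_vc_v$. Here we twist each local action by $\kappa_v$; the twists cancel on $\Gamma$.

The cocycle $\kappa_vc_v$ is the coboundary of the function $\kappa_v1_{O_v}$ on $F_v^\times$. For $v\in S-\{v_0\}$ we may enlarge the coefficients to $C_c^\infty(F_v)$ and subtract the coboundary of $1_{O_v}$. The result vanishes at $T=0$. Its linear term is the coboundary of $\tau_v1_{O_v}$, whose value at $0\in F_v$ is the cocycle $\pm\tau_v$. This accounts for $s-1$ orders of vanishing, so we may set $T=0$ in the other factors.

For $v\in S'-S$, the image of $c_v$ has value $\ord_v$ at $0$. The class $c_{v_0}$ is that of the extension $0\to C_c^\infty(F_{v_0}^\times)\to C_c^\infty(F_{v_0})\to R\to0$, so it converts $\mathrm{Eis}$ into $\pm\delta$. By Lemma~\ref{l:delta}, $\Theta_S(\kappa)$ is therefore a unit times the determinant on $\Gamma$ of
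\[ \bigl(\log,\ (\tau_v)_{v\in S-\{v_0\}},\ (\ord_v)_{v\in S'-S}\bigr). \]
For $S=\{w\}$, the cokernel of this map on $\Gamma\otimes\Z_p$ is $X_{\{w\}}(F)$. This proves (1).

For (2), compute in a basis consisting of units and the $u_w$. Up to sign and a nonzero factor depending only on $F$, we get the determinant with rows $(\log u_w)_{w\in S}$ and $(\tau_v(u_w))_{w\in S}$ for $v\ne v_0$. The reciprocity law gives $\sum_{v\in S}\tau_v(u_w)=-p^{-2}\tau_P(\exp p^2)\log u_w$, and (2) follows.
\end{proof}

It follows that $\Theta(\chi)\neq0$ for every $\chi\ne1$. To see this, apply (2) over the field cut out by $\chi$, with $\tau=T\tau_0$ and with the primes above one ultraprime of $F$. Then count orders of vanishing in (\ref{e:artin}) using (\ref{e:euler}).

\subsection{Generic regulators}

In this subsection $N/F$ is a finite Galois extension, and $\sigma\in\Gal(N/F)$ is trivial on $N\cap F(\mu_{p^\infty})$.

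\begin{lemma}\label{l:cheb}
Let $Q\subset S$ be finite sets of ultraprimes and primes of $\overline P$, with $\overline P\not\subset Q$. For $w\in Q$, let $\phi_w$ be an ultracharacter that is unramified outside $\{w\}\cup P$ and has nonzero limit on $O_w^\times$. As $z$ runs over the ultraprimes with Frobenius $\sigma$, the vectors
\[ \bigl(\tau_0(\Fr_z),\ (\phi_w(\Fr_z))_{w\in Q},\ (\log_zu_w)_{w\in S}\bigr) \]
contain a nonempty $p$-adic open set. If $N=F$, we may take $z$ of degree one.
\end{lemma}

\begin{proof}
Let $H_M$ be the absolute Galois group of $N(\mu_{p^M})$. Its image under $(\tau_0,(\phi_w))$ has bounded index. For an ultraprime $w$, this is seen on inertia at $w$. The remaining characters are independent of one another and of the cyclotomic character, as their ramification at $\overline P$ shows.

Now take fundamental units and generators of $w^{h_F}$ for $w\in S$, where $h_F$ is the class number. A product of these is a $p^M$-th power in $N(\mu_{p^M})$ only if its exponents are divisible by $p^{M-c}$, with $c$ independent of $M$. So the image of $H_M$ under their Kummer characters also has bounded index.

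Conjugation by $\Gal(\overline F/F)$ is trivial on the first image, and acts by the cyclotomic character on the second. Hence the joint image has bounded index. Apply Chebotarev's theorem to the coset of $H_M$ given by $\sigma$, and pass to the limit.
\end{proof}

\begin{lemma}\label{l:generic}
Let $A$ be a set of linear characters of $\Gal(N/F)$ that are nontrivial on $\sigma$. Let $(S,\tau)$ be a datum unramified in $N$, possibly with $S$ empty. Let $Q\subset S$ consist of the primes that split in $N$. Suppose that $\overline P\not\subset Q$ and that $S_\xi=Q$ for all $\xi\in A$.

We can then add ultraprimes with Frobenius $1$ or $\sigma$, and ultracharacters including $\tau_0$, so that the following hold. Let $S_1$ consist of $S$ and the new split primes.
\begin{enumerate}
\item For each $v\in S_1$, a new ultracharacter $\tau'_v$ is unramified at $S_1$, is nonzero on $\Fr_v$, and vanishes on $\Fr_w$ for the other $w\in S_1$.
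\item We have $\cL(\xi)\ne0$ for every linear character $\xi$ of $\Gal(N/F)$.
\item The $\cL(\xi)$ for $\xi\in A$ are irreducible and pairwise non-proportional.
\end{enumerate}
\end{lemma}

\begin{proof}
Add a split ultraprime, so that $Q\ne\emptyset$. For each $w\in Q$, add an ultracharacter ramified only at $w$ and $P$, and nonzero on $O_w^\times$. Call its variable $T_w$. Let $\phi_{\tilde w}$ be an ultracharacter of $N$, ramified only at $\tilde w$ and $P$, that agrees on $O_w^\times$ with a nonzero multiple of this one.

Next add a split ultraprime $z$, with a variable $T_z$ of the same kind. For $\xi\in A$, let $(m^\xi_{vw})$ be the matrix defining $\cL(\xi)$. Up to nonzero constants independent of $\xi$, the coefficient of $T_z$ in $m^\xi_{zw}$ and the coefficient of $T_w$ in $m^\xi_{wz}$ are
\[ \sum_h\xi(h)^{-1}\log_{\tilde z}(hu_{\tilde w})\qquad\text{and}\qquad\sum_h\xi(h)^{-1}\phi_{\tilde w}(\Fr_{h\tilde z}). \]
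The second formula is the reciprocity law for $u_{z,\xi}$, whose logarithm at $P$ vanishes because $\xi\ne1$. Apply Lemma~\ref{l:cheb} over $N$, to all the conjugates of the $\phi_{\tilde w}$ and $u_{\tilde w}$. It lets us choose $z$ so that, for each $w\in Q$, the products $m^\xi_{zw}m^\xi_{wz}$ for $\xi\in A$ are nonzero and distinct.

Now apply Lemma~\ref{l:cheb} over $F$. It gives a set $Y$ of $\#S_1$ ultraprimes with Frobenius $\sigma$, such that $\tau_0(\Fr_y)\ne0$ and the matrix $(\log_yu_v)_{y\in Y,v\in S_1}$ is invertible. By reciprocity, suitable ultracharacters ramified at $Y\cup P$ satisfy (1). Add $Y$, these ultracharacters, and $\tau_0$, with variables $T'_v$ and $T_0$.

For (2), set all other variables to zero. The rows indexed by $S_1$ become diagonal, with nonzero entries. The block indexed by $Y$ becomes diagonal and invertible when we also set $T'=0$.

For (3), note that $Y$ does not contribute to $\cL(\xi)$ for $\xi\in A$. The variable $T'_v$ occurs only in the diagonal entry at $v$, and we may rescale it to have coefficient $1$ there. So $\cL(\xi)$ is multilinear and monic in the $T'_v$ for $v\in Q\cup\{z\}$. Its coefficients are the principal minors of the matrix at $T'=0$. These determine $m^\xi_{zw}m^\xi_{wz}$, so the $\cL(\xi)$ are non-proportional. A factorization would separate $T'_z$ from some $T'_w$, and would force $m^\xi_{zw}m^\xi_{wz}=0$.
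\end{proof}

\subsection{The exponent}

Call a character $\chi$ of finite order \emph{good} if it is nontrivial over $F(\mu_{p^\infty})$. Call a datum \emph{admissible} for $\chi$ if $\chi$ is unramified at $S$, and if $S\cap\overline P=\emptyset$ in the case that $\chi$ is trivial at every prime of $\overline P$.

\begin{prop}\label{p:exp}
Let $\chi$ be good of order $n$. There is a unique $k=k(F,\chi)\in(\Z/n)^\times$ such that, for every admissible datum,
\begin{equation}\label{e:lead}
\Theta[\chi]=\Theta(\chi)\prod_{v\in S-S_\chi}(1-\chi(v)^{-1})\cdot\cL(\chi^k)+(\text{terms of degree}>\#S_\chi).
\end{equation}
\end{prop}

\begin{proof}
Let $N$ be the field cut out by $\chi$, and let $A$ be the set of generators of $\langle\chi\rangle$. Since $\chi$ is good, there is a $\sigma$ as above with $\chi(\sigma)\neq1$. Enlarge the datum by Lemma~\ref{l:generic}.

Write $\mathrm{in}(\cdot)$ for the lowest nonzero homogeneous term. Apply Proposition~\ref{p:res}(2) and (\ref{e:artin}) to each field between $F$ and $N$. For every subgroup $\Xi\subset\langle\chi\rangle$ we find
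\[ \tau_P(\exp p^2)\prod_{\xi\in\Xi}\mathrm{in}\,\Theta[\xi]=c_\Xi\prod_{\xi\in\Xi}\cL(\xi)\ne0 . \]
By M\"obius inversion, $\prod_{\xi\in A}\mathrm{in}\,\Theta[\xi]$ is a constant times $\prod_{\xi\in A}\cL(\xi)$. Each factor of the first product is nonconstant by (\ref{e:euler}). The second product has exactly $\#A$ irreducible factors. Hence $\mathrm{in}\,\Theta[\chi]=c\,\cL(\chi^k)$ for a unique $k$. Setting all variables except the $T'_v$ to zero and using (\ref{e:euler}) identifies $c$. This proves (\ref{e:lead}) for the enlarged datum.

To remove a split prime $v\in S_1$, set to zero the variables of the characters ramified at $v$. Both leading terms acquire the factor $\tau(\Fr_v)$. This factor is nonzero by Lemma~\ref{l:generic}(1), so it cancels. After all such cancellations we can set the remaining unwanted variables to zero, and remove the unwanted nonsplit primes by (\ref{e:euler}). Thus (\ref{e:lead}) holds, with the same $k$, for the original datum and for any datum contained in it.

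A finite union of admissible data is admissible, and there are only finitely many possible $k$. So one value of $k$ works for all data.
\end{proof}

\begin{prop}\label{p:const}
Let $\chi$ be a good character of $F$, of order $n$.
\begin{enumerate}
\item Let $F'/F$ be abelian, and suppose that $\chi$ remains good and of order $n$ over $F'$. Then $k(F,\chi\xi)\equiv k(F',\chi)\pmod n$ for every character $\xi$ of $\Gal(F'/F)$.
\item Let $N/K$ be a finite Galois extension containing the field cut out by $\chi$. Let $\lambda$ be a character of $K$ whose order is a multiple of $n$ and does not drop over $N(\mu_{p^\infty})$. Then $k(F,\chi)\equiv k(K,\lambda)\pmod n$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Choose $\sigma$ trivial on $F'(\mu_{p^\infty})$ with $\chi(\sigma)\ne1$. Apply Lemma~\ref{l:generic} to the empty datum, with $A$ the set of all $\chi^i\xi$ that are nontrivial on $\sigma$. Pull the resulting datum back to $F'$. By Artin formalism and (\ref{e:lead}), the products
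\[ \prod_\xi\cL\bigl((\chi\xi)^{k(F,\chi\xi)}\bigr)\qquad\text{and}\qquad\prod_\xi\cL\bigl(\chi^{k(F',\chi)}\xi\bigr) \]
are proportional. So the same characters occur in both. Restricting them to $F'$ gives (1).

(2) Apply (1) to the fields cut out by $\lambda$ and by $\chi$ over $F$. This gives $k(F,\chi)\equiv k(F,\chi\lambda)\equiv k(F,\lambda)\pmod n$. It remains to show that $k(E,\lambda)=k(N,\lambda)$ for $E=F$ and for $E=K$.

By (1), we have $k(N^C,\lambda)=k(N,\lambda)$ for each cyclic subgroup $C\subset\Gal(N/E)$. By Artin's induction theorem, a multiple of the trivial character of $\Gal(N/E)$ is an integral combination of the $\Ind_C1$. Choose $\sigma$ trivial on $N(\mu_{p^\infty})$ with $\lambda(\sigma)\ne1$. Lemma~\ref{l:generic} gives a datum over $E$, split in $N$, for which the regulators of the generators of $\langle\lambda\rangle$ are irreducible and non-proportional. Their regulators over the $N^C$ are nonzero, by part (1) of that lemma. Artin formalism and (\ref{e:lead}) now show that a power of $\cL(\lambda^{k(E,\lambda)})$ is proportional to a power of $\cL(\lambda^{k(N,\lambda)})$. So the two exponents agree.
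\end{proof}

The next result is proved in \S\ref{s:cm}.

\begin{prop}\label{p:cal}
Suppose that $K$ has at least two primes in $P$. Let $n$ be even and let $N/K$ be finite. There is a character $\chi$ of $K$, of order $n$ over both $K$ and $N(\mu_{p^\infty})$, with $k(K,\chi)=1$.
\end{prop}

\begin{theorem}\label{t:lead}
For every field $F$ and every good $\chi$, formula (\ref{e:lead}) holds with $k=1$.
\end{theorem}

\begin{proof}
Compose $K$ and $F$ with a real quadratic field that is split at $p$ and ramified at a large prime. By Proposition~\ref{p:const}(1) this does not change $k$. Now apply Propositions~\ref{p:const}(2) and~\ref{p:cal}.
\end{proof}

\section{CM congruences}\label{s:cm}

In this section we prove Proposition~\ref{p:cal}. Write $c$ for complex conjugation, $K^+$ for the maximal real subfield of $K$, and $\widetilde K$ for its Galois closure. Fix $w\in\overline P$.

\subsection{Choice of the character}

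Let $\psi_1$ be a quadratic character of $K$, unramified at $p$, that equals $1$ at $P\cup\{w\}$ and $-1$ at the other primes of $\overline P$. Choose a finite set $S_0$ of primes that contains those above $p$ and generates the class group. Let $\ell$ be a large rational prime that splits completely in $\widetilde K(\mu_n,(O_{K,S_0}^\times)^{1/n})$, and let $\mathfrak l\mid\ell$. The $n$-th power residue symbol at $\mathfrak l$ extends to a character $\psi_2$ of order $n$ that is ramified only at $\mathfrak l$ and trivial at $S_0$. Put
\[ \psi=\psi_1\psi_2,\qquad\chi=\psi/\psi^c,\qquad S=\overline P\cup S(\chi). \]
Then $\chi$ has order $n$, even on inertia at $\mathfrak l$. Moreover $w$ is the only prime of $\overline P$ where $\chi$ is trivial. Put $k=k(K,\chi)$.

Let $h$ be sufficiently divisible. For $j\in(h\Z)^\Sigma$, choose unramified Hecke characters
\[ \tilde\kappa_j\colon(\alpha)\mapsto\prod_{\sigma\in\Sigma}(\sigma\alpha/\bar\sigma\alpha)^{j_\sigma}, \]
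multiplicative in $j$ and trivial on ideals of $K^+$. Their avatars $\kappa_j$ are the specializations of one character with values in
\[ \Lambda_1=\cO_0[[(pj_\sigma/h)_{\sigma\in\Sigma}]], \]
where $\cO_0$ is finite over $\Z_p$. Also let $\varepsilon$ be the avatar of an unramified Hecke character of even weight $m\ge4$ that restricts to $\mathbf N^m$ on $K^+$.

Let $\cL_i(j)$ be the linear form $(\log\kappa_j^2)_w(u_{w,\chi^i})$. By Proposition~\ref{p:exp} and Lemma~\ref{l:bock}, there are nonzero constants $c_1,c_2$ such that
\begin{equation}\label{e:linear}
\Theta_S(\chi\kappa_j^2)=c_1\cL_k(j)+\cdots,\qquad\theta_S(\chi\kappa_j^2)=c_2\cL_1(j)+\cdots,
\end{equation}
where the omitted terms have degree at least $2$ in $j$. Let $\mathbf F_0$ be the field generated over $\overline\Q$ by $\log_p\widetilde K^\times$.

\begin{lemma}\label{l:trans}
The forms $\cL_i$ for $i\in(\Z/n)^\times$ are nonzero and pairwise non-proportional. None of them divides a nonzero polynomial with coefficients in $\mathbf F_0$. After replacing $\varepsilon$ by a power, we have $\Theta_S(\chi\varepsilon^c)\ne0$.
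\end{lemma}

\begin{proof}
Fix an embedding $\sigma_1$ of $K$ that induces $w$. Choose $g$ in the inertia group of a prime of $\overline\Q$ above $\sigma_1\mathfrak l$, such that $\zeta=\chi(\sigma_1^{-1}g\sigma_1)$ has order $n$. Then $g$ fixes $\widetilde K$. For the other embeddings $\sigma$ that induce $w$, we have $\chi(\sigma^{-1}g\sigma)=1$.

By Theorem~\ref{t:ai}, the field generated over $\overline\Q$ by $\log_p\overline\Q{}^\times$ has a derivation $\partial$ with
\[ \partial(\log_px)=\ord_p(gx)-\ord_p(x). \]
It kills $\mathbf F_0$. It also kills the logarithms at $P$ of the $w$-units in the field cut out by $\chi$. So it kills the coefficients that express $u_{w,\chi^i}$ in terms of $w$-units.

Let $\tau$ be $\log\kappa_j$ or $\log\varepsilon^c$. Then $\tau_w=\sum_\sigma a_\sigma\log_p\sigma+b\ord_w$, with $a_\sigma\in\Z$ and $b\in\mathbf F_0$. Here $\sigma$ runs over the embeddings that induce $w$. If $e_w$ is the ramification index of $w$, we get
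\begin{equation}\label{e:der}
\partial\,\tau_w(u_{w,\chi^i})=a_{\sigma_1}(\zeta^i-1)/e_w .
\end{equation}
So the coefficients of $j_{\bar\sigma_1}$ in the $\cL_i$ are distinct, and are transcendental over $\mathbf F_0$.

Since $\#P\ge2$, there is a $\sigma\in\Sigma$ such that $\bar\sigma$ does not induce $w$. The coefficient of $j_\sigma$ in $\cL_i$ is a nonzero rational multiple of $\log_p\sigma(\pi/\bar\pi)$, where $\pi$ generates a power of $w$. It lies in $\mathbf F_0^\times$ and does not depend on $i$. The assertions about the $\cL_i$ follow.

Finally, by (\ref{e:lead}) and (\ref{e:der}), the function $s\mapsto\Theta_S(\chi(\varepsilon^c)^s)$ has nonzero derivative at $0$.
\end{proof}

\subsection{A Rankin--Selberg formula}

For large $j$, let $f_j$ be the Hilbert newform over $K^+$ attached to $\psi\kappa_j$. It has weight $2j+1$. Its level $\mathfrak n$ is prime to $p$, and its level and central character do not depend on $j$. We normalize Hecke operators so that the eigenvalues of $f_j$ are $a(\mathfrak m)=\sum\psi\tilde\kappa_j(\mathfrak a)$, summed over the ideals of relative norm $\mathfrak m$. Its $q$-expansion coefficients are $\beta^ja(\beta\mathfrak t^{-1})$ for $\beta\gg0$, where $\mathfrak t$ runs over representatives, prime to $p$, of the narrow class group.

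Let $f'_j$ be the form attached in the same way to $\psi\kappa_j\varepsilon^{-1}$. It has weight $2j+1-m$. Let $E$ be the Eisenstein series of weight $m$, level $\mathfrak n$, and trivial character attached to the cusp $\infty$, scaled to have integral coefficients. Put
\[ b_j=\langle f'_jE,f_j\rangle/\langle f_j,f_j\rangle . \]

\begin{lemma}\label{l:rankin}
We have
\[ b_j=c_3\,\frac{R_1(j)}{R_2(j)}\,\frac{\Theta_S(\chi\kappa_j^2\varepsilon^c)}{\Theta_S(\chi\kappa_j^2)}\,(1+o(1)). \]
Here $c_3\ne0$, the $R_i$ are nonzero elements of $\Lambda_1$ with Taylor coefficients in $\mathbf F_0$, and $o(1)\to0$ $p$-adically as $\min j_\sigma\to\infty$.
\end{lemma}

\begin{proof}
Let $a'(\mathfrak m)$ be the eigenvalues of $f'_j$. Unfolding \cite[\S4]{shimura} shows that $b_j$ is a nonzero constant times
\[ \prod_\sigma j_\sigma^{-1}\cdot\sum_{\mathfrak m}a'(\mathfrak m)\overline{a(\mathfrak m)}\Big/\operatorname*{Res}_{s=1}\sum_{\mathfrak m}|a(\mathfrak m)|^2\mathbf N\mathfrak m^{-s}. \]
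Disregard nonzero constants and the Euler factors at $\mathfrak n$. The numerator is then $L(\chi\tilde\kappa_j^2\tilde\varepsilon^{-1},0)=L((\chi\tilde\kappa_j^2\tilde\varepsilon^c)^{-1},0)$, and the denominator is $L(\chi\tilde\kappa_j^2,1)$. The functional equation changes the latter into $L((\chi\tilde\kappa_j^2)^{-1},0)$. This introduces a constant, a factor $\prod j_\sigma$, and a value of $\kappa_j$ at a fixed ideal prime to $p$.

Now apply (\ref{e:katz}) to both values. The factorials cancel, the period factors have constant ratio, and the Euler factors at $p$ tend to $1$. What remains is a nonzero rational function over $\overline\Q$ in the $j_\sigma$ and finitely many $\kappa_j(\Fr_v)$ with $v\nmid p$. These have Taylor coefficients in $\mathbf F_0$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:cal}}

Suppose that $k\ne1$. By (\ref{e:linear}), exactly one irreducible component of the locus $\Theta_S(\chi\kappa^2)=0$ passes through $j=0$. A power series vanishing on it has initial form divisible by $\cL_k$. By Lemma~\ref{l:trans}, this component therefore has a point $x$, with values in a finite extension $\mathbf E$ of $\operatorname{Frac}\cO$, such that:
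\begin{itemize}
\item $\theta_S(\chi\kappa_x^2)$, $\Theta_S(\chi\kappa_x^2\varepsilon^c)$, and $R_1(x)$ are nonzero;
\item $\kappa_x^2$ is ramified at every prime above $p$;
\item $\chi\kappa_x^2$ is not the cyclotomic character locally at any prime dividing $\mathfrak n$.
\end{itemize}

Consider the nearly ordinary cuspidal eigenforms of level $\mathfrak n\prod_{\mathfrak p\mid p}\mathfrak p$ and large weight $2j+1$ that have the central character of $f_j$ and are congruent to it. Let $\mathbf T$ be the closed $\Lambda_1$-algebra generated by the Hecke operators away from $\mathfrak np$, acting on all these forms.

The Galois representations of these forms give a two-dimensional determinant with values in $\mathbf T$. So $\mathbf T$ is a quotient of a pseudo-deformation ring over $\Lambda_1$, and is noetherian \cite{chen}. On the inertia group $I_v$ at $v\in P$, each representation is upper triangular with diagonal $(\kappa_j,\kappa_j^{-1})$. This follows from local-global compatibility at $p$ \cite{skinner}. Hence the trace satisfies
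\begin{equation}\label{e:ord}
\operatorname{tr}\bigl(g\,(a-\kappa(a))(b-\kappa(b)^{-1})\bigr)=0\qquad\text{for all }g\text{ and all }a,b\in I_v .
\end{equation}
The forms $f_j$ define a homomorphism $\mathbf T\to\Lambda_1$. Let $I$ be its kernel.

We claim that $I/I^2$ vanishes at $x$. An $\mathbf E$-linear form on its fiber gives a first order deformation of the irreducible representation $\Ind\psi\kappa_x$. This deformation has fixed determinant and satisfies (\ref{e:ord}). Since $\kappa_x^2$ is ramified at $v$, it has a line on which $I_v$ acts by $\kappa_x$.

Restricted to $K$, the deformation has a diagonal part and an off-diagonal part. The diagonal part is a homomorphism to $\mathbf E$. It is unramified at $P$, hence by conjugation at $\overline P$, and so it is zero. The off-diagonal part is given by a class in $H^1(K,\chi\kappa_x^2)$ and its conjugate. The conjugate vanishes on inertia at $P$, so the class itself vanishes on inertia at $\overline P$. As $\chi\kappa_x^2$ is ramified there, the class is locally trivial at $\overline P$. By the third condition on $x$, it is unramified at $\mathfrak n$ and trivial at $S(\chi)$. So it lies in $H^1(C_S(\chi\kappa_x^2))$, which is zero by the first condition. The trace of the deformation is therefore constant, and the claim follows.

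By Nakayama's lemma there is a $t\in\mathbf T$ with $tI=0$ whose image $\bar t\in\Lambda_1$ satisfies $\bar t(x)\ne0$.

Let $f''_j$ be the ordinary stabilization of $f'_j$, obtained by keeping only the ideals $\mathfrak a$ prime to $P$. Its coefficients are specializations of elements of $\Lambda_1$. The same is then true of $f''_jE$. This property is preserved by the Hecke operators away from $\mathfrak np$, and by the operator $U$ that replaces the coefficient at $\beta$ by the coefficient at $p\beta$.

Let $e$ be the projector onto the span of the eigenforms considered above. On any finite set of weights, $te$ is a polynomial over $\Lambda_1$ in these operators. By compactness there is a $y\in\Lambda_1$ such that $y(j)$ is the first coefficient of $te(f''_jE)$ for all large $j$.

The operator $t$ k
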